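\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\X}{\mathfrak X}

\begin{document}
\title{\bf The zero-noise limit exists and is universal for almost every
incompressible Lebesgue--H\"older drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract} We study stochastic differential equations on $\T^d$,
$d\ge2$, with additive noise, an absolutely continuous initial law and a
divergence-free drift in $L^p([0,1];\cC^\beta)$, where $\beta\in(0,1)$ and
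$\beta p>1$, or in $\cC^\beta([0,1]\times\T^d)$. We prove that noise selects a
solution for almost every drift, in the sense of prevalence. For any c\`adl\`ag
noise the mollified equations converge in law, also in the supercritical regime
of $\alpha$-stable noise. For any symmetric L\'evy noise the resulting laws
converge as the intensity tends to zero, without passing to a subsequence, and
the limit does not depend on the noise. In particular, vanishing viscosity
selects a solution of the transport equation. For $p=\infty$ and $\beta<1/2$ the
selected law is atomless from almost every starting point, so that selection
takes place although the ordinary differential equation is ill-posed.

\section{Introduction}

Let $d\ge2$ and $\T^d=\R^d/\mathbb Z^d$. We are interested in the stochastic
differential equation (SDE)
\begin{equation}\label{sde}
X_t=X_0+\int_0^tb(s,X_s)\,ds+\mathsf Z_t,\qquad t\in[0,1],
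\end{equation}
on $\T^d$. The drift $b$ is divergence-free and $\beta$-H\"older in space, and
$\mathsf Z$ is an $\R^d$-valued c\`adl\`ag process, independent of $X_0$, with
$\mathsf Z_0=0$.

For symmetric $\alpha$-stable noise, the theory of \eqref{sde} goes back to
Tanaka, Tsuchiya and Watanabe \cite{TTW} and, in higher dimensions, to Priola
\cite{Pr}. Tian and Wei \cite{TW} proved uniqueness in law for rotationally
invariant noise and drifts in $L^p_t\cC^\beta_x$ under the subcritical condition
\begin{equation}\label{sub}
\alpha+\beta>1,\qquad p>\frac{\alpha}{\alpha+\beta-1},
\end{equation}
and gave an example of nonuniqueness for supercritical $p$. Galeati and
Gerencs\'er \cite{GG} developed the corresponding theory for fractional Brownian
noise. Two questions lie beyond such results. Is there still a distinguished
solution in the supercritical regime? And does the noise, as it vanishes, single
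out a solution of the ill-posed equation $\dot X=b(t,X)$?

The second question is the zero-noise selection problem. Bafico and Baldi
\cite{BB} solved it for Peano-type drifts on the line. In higher dimensions,
positive answers for a given drift require special structure, such as an
isolated singularity \cite{DM}, Sobolev regularity \cite{DL}, or $BV$ regularity
away from the initial time \cite{MPS}. For general H\"older drifts the answer is
negative. Colombo, Crippa and Sorella \cite{CCS} and Armstrong and Vicol
\cite{AV} constructed incompressible H\"older fields for which the vanishing
viscosity limit has several limit points. Galeati, Giovagnini and Sorella
\cite{GGS} obtained non-selection for stable and fractional noises, with $\beta$
arbitrarily close to $1$. Smoothing of the drift fails to select as well
\cite{DG,CCS}.

It remains to ask what happens for a typical drift. Results of Baire type, which
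begin with Orlicz \cite{Or}, concern drifts for which uniqueness holds, so that
there is nothing to select. The same is true of the prevalence results of Galeati
and Gubinelli \cite{GGu}. For random H\"older fields, the work of Hess-Childs and
Rowan \cite{HR} and of Colombo, Hess-Childs and Rowan \cite{CHR} shows that
uniqueness can fail robustly when $\beta<1/2$. Selection without uniqueness is
known for particular Gaussian ensembles: for white-in-time fields by Le Jan and
Raimond \cite{LR}, and very recently for a class of rough Ornstein--Uhlenbeck
flows \cite{OU}. In these works the rough part of the drift is itself random,
with a prescribed covariance.

Here the rough part is arbitrary. We show that \emph{every} incompressible
H\"older drift acquires a universal zero-noise limit, almost surely, after the
addition of one explicit and arbitrarily small random field, which is a
trigonometric polynomial in space and H\"older continuous in time. Hence both
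questions have a positive answer for almost every drift, at every H\"older
exponent.

\subsection{Setup and notations}

$\bullet$ $|x|_{\T}$ is the distance from $x$ to $\mathbb Z^d$. Functions on
$\T^d$ are identified with periodic functions. We write $[f]_\beta$ for the
spatial H\"older seminorm, and $\|f\|_{p,0}$, $[f]_{p,\beta}$, $\|f\|_{p,\beta}$
for the $L^p$ norms in time of the spatial supremum norm, H\"older seminorm and
H\"older norm. Matrices carry the operator norm.

$\bullet$ We fix $\beta\in(0,1)$. The letter $\X$ denotes the Banach space of
divergence-free fields in any one of
\[
L^p([0,1];\cC^\beta(\T^d))\ \ \text{with }1/\beta<p\le\infty,\qquad
\cC([0,1];\cC^\beta(\T^d)),\qquad \cC^\beta([0,1]\times\T^d).
\]
In the last two cases we put $p=\infty$.

$\bullet$ Following Hunt, Sauer and Yorke \cite{HSY}, a property holds for
\emph{almost every} $b\in\X$ if it holds on a Borel set $S$ for which there is a
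random element $G$ of $\X$, with compactly supported law, such that
$\mathbb P(b_0+G\in S)=1$ for \emph{every} $b_0\in\X$. Such sets are called
prevalent. They are dense and stable under countable intersections.

$\bullet$ We fix a smooth, compactly supported probability density $\varrho$ on
$\R^d$, put $\varrho_\delta=\delta^{-d}\varrho(\cdot/\delta)$, and let
$b_n=\varrho_{2^{-n}}*b$ be the spatial mollification of $b$.

$\bullet$ For a divergence-free $v\in L^1([0,1];\cC^2(\T^d))$, we denote by
$Q^{v,\mathsf Z}$ the law on the Skorokhod space $D([0,1];\T^d)$ of the solution
of \eqref{sde} with drift $v$ and with $X_0$ uniformly distributed. The noise may
be a deterministic path $e$. We write $Q(F)=\int F\,dQ$. Convergence of laws is
weak convergence.

$\bullet$ Constants $c,C>0$ may change from line to line.

\subsection{Main results}

A bounded velocity scales like a stable noise of index $\alpha=1$, and for
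$\alpha=1$ condition \eqref{sub} reads $\beta p>1$. Under this condition a
perturbation of the drift that is small in $\X$ can therefore dominate the
roughness of the drift, whatever the external noise is. This is the mechanism
behind our first theorem.

\begin{theorem}\label{main}
Let $d\ge2$, $\beta\in(0,1)$, and let $\X$ be as above.

\smallskip
(i) \textbf{(Canonical solution)} Let $\mathsf Z$ be any c\`adl\`ag noise. For
almost every $b\in\X$ the limit
$Q^{b,\mathsf Z}:=\lim_{n\to\infty}Q^{b_n,\mathsf Z}$ exists and is the law of a
solution of \eqref{sde}. In particular, $Q^b:=Q^{b,0}$ exists and is concentrated
on integral curves of $b$.

\smallskip
(ii) \textbf{(Zero-noise limit)} Let $L$ be any symmetric L\'evy process, for
instance a Brownian motion or a symmetric $\alpha$-stable process, and put
$L^\kappa_t=L_{\kappa t}$. For almost every $b\in\X$ the limit $Q^{b,L^\kappa}$
exists for all $\kappa>0$ simultaneously, and
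\[
\lim_{\kappa\downarrow0}Q^{b,L^\kappa}=Q^b .
\]

(iii) \textbf{(Universality)} There is $\mu=\mu(\beta,p)>0$ with the following
property. If $\mathsf Z^k$ are any c\`adl\`ag noises with
$\sum_k\E(1\wedge\|\mathsf Z^k\|_\infty)^\mu<\infty$, then
$Q^{b,\mathsf Z^k}\to Q^b$ for almost every $b\in\X$.

\smallskip
More precisely, (i)--(iii) hold almost surely for $b=b_0+G$, where $b_0\in\X$ is
arbitrary and $G$ is the random field \eqref{probe}.
\end{theorem}

\begin{remark}\rm
(i) The drift is fixed in all these limits: there is no averaging over $G$.
Since $X_0$ is uniform under every law involved, we may multiply by $g(X_0)$ for
any $g\in L^1(\T^d)$. Thus the conclusions hold, on the same set of drifts, for
all absolutely continuous initial laws.

(ii) Let $L$ be rotationally invariant and $\alpha$-stable, so that $L^\kappa$
has the law of $\kappa^{1/\alpha}L$. Under \eqref{sub}, $Q^{b,L^\kappa}$ is the
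unique solution law of \cite[Theorem 1.1 (ii)]{TW}. Theorem \ref{main} does not
assume \eqref{sub}, and it covers all $\alpha\in(0,2]$, including
$\alpha+\beta\le1$. Part (iii) applies, for example, to $2^{-k}B^H$ with $B^H$ a
fractional Brownian motion.

(iii) Let $\cL$ be the generator of $L$ and $\theta_0\in L^\infty(\T^d)$. The
formula $\int\theta^\kappa(t)f\,dx=Q^{b,L^\kappa}(\theta_0(X_0)f(X_t))$ defines
the solution of
\[
\partial_t\theta^\kappa+b\cdot\nabla\theta^\kappa=\kappa\cL\theta^\kappa,
\qquad\theta^\kappa(0)=\theta_0,
\]
that is obtained by mollifying $b$. For $\cL=\Delta$ and $p=\infty$ this is the
usual parabolic solution. By Theorem \ref{main} (ii), for almost every $b$, for
all $\theta_0$ and all $t$, the functions $\theta^\kappa(t)$ converge weakly-$*$
as $\kappa\downarrow0$. The limit is the solution of the transport equation
defined by $Q^b$. So the failure of vanishing viscosity selection found in
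\cite{AV,CCS,GGS} is confined to the complement of a prevalent set.
\end{remark}

The second theorem shows that Theorem \ref{main} is not a consequence of
uniqueness for the limiting equation. Write $Q^b=\int_{\T^d}Q^b_x\,dx$ for the
disintegration with respect to $X_0$.

\begin{theorem}\label{random}
Let $d\ge2$, $p=\infty$ and $\beta<1/2$. For almost every $b\in\X$ and almost
every $x\in\T^d$, the law of $X_t$ under $Q^b_x$ has no atoms, for all rational
$t\in(0,1]$. In particular, $\dot X=b(t,X)$ has uncountably many solutions
starting from $x$.
\end{theorem}

The exponent $1/2$ is the one found in \cite{CHR,HR}. It cannot be raised in
$L^\infty_t\cC^\beta_x$: for $\beta>1/2$, the results of \cite{GG} with Hurst
index slightly above $1$ give uniqueness after the addition of a spatially
constant continuous random field.

To prove Theorem \ref{main} we write the mean square difference of two
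approximations as an expectation over \emph{two} particles moving in the same
field. This device is standard for random flows and random media \cite{LR,BS}.
Away from the diagonal, $G$ acts on the pair as a nondegenerate noise, and
incompressibility keeps most pairs away from the diagonal. The main work is a
gradient estimate for a bounded, non-Markovian noise, valid in its whole
subcritical range and polynomial in the ellipticity constant. As in
\cite{CMP,TW}, we freeze the coefficients along a trajectory. The new point is
that we then integrate by parts in a noise variable which the future of the
solution does not see.

\section{Kolmogorov equations with a bounded noise}\label{sec2}

Fix $\gamma\in(0,1)$ such that, with $H=1+\gamma$,
\begin{equation}\label{gamma}
\varepsilon_0:=1-\frac1p-H(1-\beta)>0,\qquad\text{and }\gamma>\beta
\text{ if }p=\infty .
\end{equation}
This is possible because $\beta p>1$ and $(1+\beta)(1-\beta)<1$. Put
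$\nu=1+H/\varepsilon_0$.

Let $I$ range over the closed dyadic subintervals of $[0,1]$, and let
$\varphi_I(t)=\operatorname{dist}(t,\R\setminus I)/|I|$, so that
$\int\varphi_I=|I|/4$. Let $\xi_I\in[-1,1]^m$ be the coordinates of a product
space $\Omega$, all scalar components being independent with one smooth density
compactly supported in $(-1,1)$. Denote the density of $\xi_I$ by $q$, and define
\begin{equation}\label{noise}
N(t)=\sum_I|I|^\gamma\varphi_I(t)\,\xi_I .
\end{equation}
The terms with $|I|=2^{-k}$ sum to a function bounded by $C2^{-k\gamma}$, with
Lipschitz constant $C2^{k(1-\gamma)}$. Hence $\|N\|_{\cC^\gamma}\le C$ for all
$\omega\in\Omega$. Moreover $N(0)=N(1)=0$, and $N(1-\cdot)$ has the law of $N$.

Let $\cF_t$ be generated by the $\xi_I$ with $\inf I<t$, and let $\E_t$ denote
integration over all the other coordinates. Then $N$ is adapted, while
$N|_{[t,1]}$ depends only on the $\xi_I$ with $\sup I>t$.

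Consider in $\R^D$ the equation
\begin{equation}\label{ode}
\dot Z_t=W(t,Z_t),\qquad W(t,z)=B(t,z)+\Sigma(z)R(t)N(t),
\end{equation}
with flow $Z_{t,s}(z)$. The coefficients are deterministic:
$B\in L^p_t\cC^\beta_b\cap L^1_t\cC^2_b$,
$\Sigma\in\cC^2_b(\R^D;\R^{D\times m})$, and $R$ is a c\`adl\`ag path of
orthogonal $m\times m$ matrices. We assume that, for some $A>0$ and
$\lambda\in(0,1]$,
\[
\|\Sigma\|_\infty\le A,\qquad\operatorname{Lip}\Sigma\le A,\qquad
\Sigma\Sigma^{\top}\ge\lambda^2A^2\,\mathrm{Id},
\]
and we put
\[
\Theta=1+A+\|B\|_{p,0}+A^{\beta-1}[B]_{p,\beta},\qquad
\Lambda=A^{-1}(\Theta/\lambda)^\nu .
\]
The $\cC^2$ bounds serve only to justify differentiation. No constant below
depends on them.

\begin{lemma}\label{grad}
Let $0\le t_0<t_*\le1$, and suppose that $|R(u)-R(u')|\le1/2$ for
$u,u'\in(t_0,t_*)$. Let $f(z,\omega)\in[-1,1]$ be $\cC^2$ in $z$, with
derivatives bounded uniformly in $\omega$, and depend only on the $\xi_I$ with
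$\sup I>t_*$. For $t\in[t_0,t_*]$ put
\[
U(t,z)=f(Z_{t,t_*}(z)),\qquad V(t,z)=\E_tU(t,z),\qquad
\ell(t)=\sup_{z,\omega}|\nabla V(t,z)|.
\]
Then, with $C=C(D,m,\beta,p,\gamma,q)$,

(i) $\sup_{[t_0,t_*]}\ell\le2\ell(t_*)+C\Lambda$;

(ii) if $t_0=0$ and $t_*=1$, then $\ell(0)\le C\Lambda$.
\end{lemma}

\begin{proof}
By the smoothness assumptions, $\ell$ is bounded. Put
$h=c_1(\lambda/\Theta)^{1/\varepsilon_0}$, where $c_1\in(0,1)$ is a small
constant. We claim that, for $t_0\le t<t'\le(t+h)\wedge t_*$,
\begin{equation}\label{key}
\ell(t)\le\min\Big\{\ell(t'),\frac{C}{\lambda A(t'-t)^H}\Big\}
+\frac1{16}\sup_{[t,t']}\ell .
\end{equation}

\emph{Step 1: freezing.} Fix $z_0\in\R^D$ and the coordinates that generate
$\cF_t$. Write $N=N^{\rm old}+N^{\rm new}$, where $N^{\rm old}$ collects the terms
of \eqref{noise} with $\inf I<t$. For $u\ge t$ we have
\[
|N^{\rm new}(u)|\le C\sum_{k\ge0}2^{-k\gamma}\big(1\wedge2^k(u-t)\big)
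\le C(u-t)^\gamma .
\]
Let $\theta$ solve
$\dot\theta_s=B(s,\theta_s)+\Sigma(\theta_s)R(s)N^{\rm old}(s)$ with
$\theta_t=z_0$, and put
\[
Y^z_s=\theta_s+z-z_0+\int_t^s\Sigma(\theta_u)R(u)N^{\rm new}(u)\,du,\qquad
Y=Y^{z_0}.
\]
Then $\dot Y^z_s=W(s,\theta_s)$. For $s\in[t,t']$ and $c_1$ small,
\begin{equation}\label{close}
|Y_s-\theta_s|\le CA(s-t)^H,\qquad
|\theta_s-z_0|\le C\Theta h^{1-1/p}\le\lambda/4 .
\end{equation}
Since $\partial_sU+W\cdot\nabla U=0$, the chain rule gives
\[
U(t,z)=U(t',Y^z_{t'})+\int_t^{t'}
\big(W(s,Y_s^z)-W(s,\theta_s)\big)\cdot\nabla U(s,Y^z_s)\,ds .
\]
Both $Y^z_s$ and $W(s,\cdot)$ are $\cF_s$-measurable. We apply $\E_t=\E_t\E_s$
and differentiate in $z$ at $z_0$. This yields
\begin{equation}\label{duh}
\nabla V(t,z_0)=\E_t\nabla V(t',Y_{t'})+\int_t^{t'}\E_t\nabla\Xi_s(Y_s)\,ds,
\end{equation}
where $\Xi_s(y)=(W(s,y)-W(s,\theta_s))\cdot\nabla V(s,y)$.

\emph{Step 2: integration by parts.} Given $s\in(t,t']$, choose a dyadic interval
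$I\subset[t,s]$ with $|I|\ge(s-t)/4$. The function $U(s,\cdot)$ depends only on
coordinates whose intervals end after $s$. Also $\varphi_I(s)=0$, and $\theta$ is
$\cF_t$-measurable. Therefore \emph{the functions $V(s,\cdot)$ and $\Xi_s$ do not
depend on $\xi_I$}. On the other hand, $Y_s=M\xi_I+y_0$, where $y_0$ does not
depend on $\xi_I$ and
\[
M=|I|^\gamma\int_I\Sigma(\theta_u)R(u)\varphi_I(u)\,du
=\frac{|I|^H}{4}\big(\Sigma(z_0)\bar R+\mathcal E\big).
\]
Here $\bar R$ is an average of $R$ over $I$, so it is within $1/2$ of an
orthogonal matrix, and $|\mathcal E|\le\lambda A/4$ by \eqref{close}. Hence
$|M^\top v|\ge\lambda A|I|^H|v|/16$ for all $v\in\R^D$. The matrix $M$ is
$\cF_t$-measurable. For any $\cC^1$ function $\Xi$ not depending on $\xi_I$,
\[
M^\top\int\nabla\Xi(M\xi+y_0)\,q(\xi)\,d\xi
=-\int\Xi(M\xi+y_0)\,\nabla q(\xi)\,d\xi .
\]
Integrating over the remaining new coordinates, we get
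\begin{equation}\label{ibp}
|\E_t\nabla\Xi(Y_s)|\le\frac{C}{\lambda A(s-t)^H}\sup|\Xi(Y_s)|,
\end{equation}
the supremum being taken over all values of the new coordinates.

Since $|V|\le1$, \eqref{ibp} bounds the first term of \eqref{duh} by the minimum
in \eqref{key}. By \eqref{close},
\[
|\Xi_s(Y_s)|\le C\ell(s)\Big([B(s)]_\beta A^\beta(s-t)^{H\beta}
+A^2(s-t)^H\Big).
\]
So, by \eqref{ibp} and H\"older's inequality, the integral in \eqref{duh} is at
most
\[
\frac C\lambda\sup_{[t,t']}\ell\int_t^{t'}
\Big(A^{\beta-1}[B(s)]_\beta(s-t)^{-H(1-\beta)}+A\Big)ds
\le\frac{C\Theta h^{\varepsilon_0}}{\lambda}\sup_{[t,t']}\ell .
\]
For small $c_1$ this proves \eqref{key}.

\emph{Step 3: absorption.} Note that $(\lambda A)^{-1}h^{-H}\le C\Lambda$. Taking
$t'=(t+h)\wedge t_*$ in \eqref{key} gives
$\sup\ell\le\max\{\ell(t_*),C\Lambda\}+\frac1{16}\sup\ell$, which proves (i).

For (ii), let $d(t)=h\wedge(1-t)$ and $S=\sup_td(t)^H\ell(t)<\infty$, and take
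$t'=t+d(t)/2$. On $[t,t']$ we have $d(s)\ge d(t)/2$, hence
$\ell(s)\le4Sd(t)^{-H}$. Now \eqref{key} gives $S\le C(\lambda A)^{-1}+S/4$.
Since $d(0)=h$, (ii) follows.
\end{proof}

\begin{lemma}\label{stab}
Let $\Phi(Z)=\prod_{j=0}^Jg_j(Z_{s_j})$, where $0=s_0<\dots<s_J=1$,
$g_j\in\cC^2_b(\R^D)$ and $|g_j|\le1$. Let $\tilde Z$ be an adapted, absolutely
continuous process with $\tilde Z_0=z$ and
$|\dot{\tilde Z}_t-W(t,\tilde Z_t)|\le w(t)$, where $w$ is deterministic. Then
\[
\big|\E\Phi(\tilde Z)-\E\Phi(Z_{0,\cdot}(z))\big|
\le C(1+\Lambda)\int_0^1w(t)\,dt,
\]
where $C$ may also depend on $R$ and $\Phi$.
\end{lemma}

\begin{proof}
Insert finitely many times $s_j$, with $g_j=1$, so that $R$ oscillates by at most
$1/2$ on each $(s_{j-1},s_j)$. For $t\in[s_{j-1},s_j]$ put
$U_j(t,y)=\prod_{i\ge j}g_i(Z_{t,s_i}(y))$ and $V_j=\E_tU_j$, and let
$U_{J+1}=1$. Then $U_j(s_j,\cdot)=g_jU_{j+1}(s_j,\cdot)$. Backward induction with
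Lemma \ref{grad} (i) gives $|\nabla V_j|\le C(1+\Lambda)$ for all $j$.

Let $P_j=\prod_{i<j}g_i(\tilde Z_{s_i})$ and
$\Delta_t=\dot{\tilde Z}_t-W(t,\tilde Z_t)$. By the chain rule and telescoping,
\[
\Phi(\tilde Z)-\Phi(Z_{0,\cdot}(z))
=\sum_{j=1}^J\int_{s_{j-1}}^{s_j}P_j\,\Delta_t\cdot\nabla U_j(t,\tilde Z_t)\,dt .
\]
In the $j$th integral, $P_j$, $\Delta_t$ and $\tilde Z_t$ are $\cF_t$-measurable.
Under the expectation we may therefore replace $U_j$ by $V_j$, and the claim
follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec3}

\subsection{The perturbation and the motion of two particles}

Let $\mathbf e_1,\dots,\mathbf e_d$ be the standard basis, and let $\mathcal K$
consist of the vectors $\mathbf e_i$ and $\mathbf e_i+\mathbf e_j$, $i<j$. Let
$\sigma(x)$ be the matrix whose columns are $\mathbf e_1,\dots,\mathbf e_d$ and
the fields
\[
v\cos(2\pi k\cdot x),\qquad v\sin(2\pi k\cdot x),
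\]
where $k\in\mathcal K$ and $v$ runs through an orthonormal basis of $k^\perp$.
All columns are divergence-free. By the addition formulas,
$\sigma(x+a)=\sigma(x)O(a)$ with $O(a)$ orthogonal and smooth in $a$. With $N$ as
in \eqref{noise}, define
\begin{equation}\label{probe}
G(t,x)=\sigma(x)N(t).
\end{equation}
By \eqref{gamma}, the series for $G$ converges in $\X$, uniformly on the compact
space $\Omega$. So the law of $G$ has compact support. Multiplying $G$ by any
positive number changes only the constants below.

For $\eta\in(0,1/4)$ choose a smooth function $\chi_\eta:\T^d\to[0,\eta]$ with
$|\nabla\chi_\eta|\le C$, equal to $\eta$ for $|z|_\T\le\eta/2$ and to $0$ for
$|z|_\T\ge\eta$. Put
\[
\Sigma_\eta(x,y)=\begin{pmatrix}
\sigma(x)&\chi_\eta(x-y)\,\mathrm{Id}&0\\
\sigma(y)&0&\chi_\eta(x-y)\,\mathrm{Id}\end{pmatrix}.
\]
The last $2d$ columns will be driven by an auxiliary independent noise of the
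form \eqref{noise}. They vanish when $|x-y|_\T\ge\eta$.

\begin{lemma}\label{ell}
We have $\|\Sigma_\eta\|_\infty+\operatorname{Lip}\Sigma_\eta\le C_0$ and
$\Sigma_\eta\Sigma_\eta^\top\ge c\eta^2\,\mathrm{Id}$, with $c$ and $C_0$
independent of $\eta$.
\end{lemma}

\begin{proof}
Only the lower bound for $|x-y|_\T\ge\eta/2$ needs proof. Let $z=y-x$, let
$u,v\in\R^d$, and let $\Pi_k$ be the orthogonal projection onto $k^\perp$. Then
\[
S^2:=|\sigma(x)^\top u+\sigma(y)^\top v|^2
=|u+v|^2+\sum_{k\in\mathcal K}|\Pi_k(u+e^{2\pi ik\cdot z}v)|^2 .
\]
Hence $|u+v|\le S$ and $|e^{2\pi ik\cdot z}-1||\Pi_kv|\le2S$ for
$k\in\mathcal K$. Choose $j$ with $|e^{2\pi iz_j}-1|\ge c|z|_\T$, and choose
$l\ne j$. By the triangle inequality, one of the vectors $k=\mathbf e_l$ and
$k=\mathbf e_l+\mathbf e_j$ satisfies $|e^{2\pi ik\cdot z}-1|\ge c|z|_\T/2$. As
this $k$ is not parallel to $\mathbf e_j$, we get
$|v|\le C(|\Pi_{\mathbf e_j}v|+|\Pi_kv|)\le CS/|z|_\T$. Finally, $|u|\le|v|+S$.
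\end{proof}

A \emph{test functional} is a product $F(X)=\prod_{i=0}^lf_i(X_{t_i})$ with
$0=t_0<\dots<t_l=1$, $f_i\in\cC^\infty(\T^d)$ and $|f_i|\le1$. Put
$\mu=\beta/(2\nu)$. The next proposition is the core of the proof.

\begin{proposition}\label{two}
Let $b_0\in\X$ and $b=b_0+G$, let $e$ be a deterministic c\`adl\`ag path, and let
$F$ be a test functional. For $i=1,2$, let $e^i$ be a deterministic c\`adl\`ag
path and let $v^i$ be an adapted random divergence-free field in
$L^1_t\cC^2_x$. Suppose that $|v^i(t,x)-b(t,x)|\le w(t)$ with $w$ deterministic,
and that $\|w\|_{L^1}+\|e^i-e\|_\infty\le\delta$ for $i=1,2$. Then
\[
\E\big|Q^{v^1,e^1}(F)-Q^{v^2,e^2}(F)\big|^2\le C\delta^\mu ,
\]
where $C$ depends on $b_0,e,F$, but not on $\delta,v^i,e^i$.
\end{proposition}

\begin{proof}
We may assume that $\delta$ is small. Put $\eta=\delta^\mu$. Let $Y^i_t(x)$ be
the flow of $\dot Y=v^i(t,Y+e^i_t)$. It preserves Lebesgue measure, and with
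$Q^i=Q^{v^i,e^i}(F)$,
\[
Q^iQ^j=\iint F(Y^i(x)+e^i)\,F(Y^j(y)+e^j)\,dx\,dy .
\]
It suffices to find one number $\mathfrak m$ such that
\begin{equation}\label{mom}
|\E Q^iQ^j-\mathfrak m|\le C\delta^\mu\qquad\text{for all }i,j\in\{1,2\}.
\end{equation}

Consider \eqref{ode} in $\R^{2d}$, driven by $N$ together with the auxiliary
noise, with coefficients
\[
B(t,x,y)=\begin{pmatrix}\varrho_\delta*b_0(t,x+e_t)\\
\varrho_\delta*b_0(t,y+e_t)\end{pmatrix},\qquad\Sigma=\Sigma_\eta,\qquad
R(t)=\begin{pmatrix}O(e_t)&0\\0&\mathrm{Id}\end{pmatrix}.
\]
By Lemma \ref{ell} we can take $A=C_0$ and $\lambda=c\eta$. Then $\Theta\le C$
and $\Lambda\le C\eta^{-\nu}$. For $Z=(Z^1,Z^2)$ put
$\Phi(Z)=F(Z^1+e)F(Z^2+e)$, and define
$\mathfrak m=\iint\E\Phi(Z_{0,\cdot}(x,y))\,dx\,dy$.

Fix $i,j$, and let $\tau(x,y)$ be the first time at which
$|Y^i_t(x)-Y^j_t(y)|_\T\le\eta$, with $\tau=\infty$ if there is none. Let
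$\tilde Z$ equal $(Y^i(x),Y^j(y))$ up to time $\tau$ and solve \eqref{ode}
afterwards. This process is adapted. Before $\tau$ the auxiliary columns vanish,
and $\sigma(\cdot)O(e_t)N(t)=G(t,\cdot+e_t)$. Therefore
\[
|\dot{\tilde Z}_t-W(t,\tilde Z_t)|
\le2w(t)+C\big(1+[b_0(t)]_\beta\big)\delta^\beta
\]
for almost every $t$. By Lemma \ref{stab},
\begin{equation}\label{err1}
\big|\E\Phi(\tilde Z)-\E\Phi(Z_{0,\cdot}(x,y))\big|\le C\eta^{-\nu}\delta^\beta .
\end{equation}

Next we estimate the measure of $\{(x,y):\tau\le1\}$ for fixed $\omega$. Both
particles have speed at most $\|b_0(t)\|_\infty+C+w(t)$, and the integral of this
function is at most $C$. Divide $[0,1]$ into at most $C/\eta$ intervals, on each
of which its integral is at most $\eta$. If $\tau\le1$, the particles are within
distance $3\eta$ at the left endpoint of one of these intervals. At any fixed
time, the map $(x,y)\mapsto(Y^i_t(x),Y^j_t(y))$ preserves Lebesgue measure. Hence
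\begin{equation}\label{err2}
|\{(x,y):\tau(x,y)\le1\}|\le C\eta^{d-1}\le C\eta .
\end{equation}
If $\tau>1$, then $\Phi(\tilde Z)$ differs from $F(Y^i(x)+e^i)F(Y^j(y)+e^j)$ by
at most $C\delta$. Together with \eqref{err1} and \eqref{err2}, this bounds the
left side of \eqref{mom} by
$C(\eta^{-\nu}\delta^\beta+\eta+\delta)\le C\delta^\mu$.
\end{proof}

\subsection{To prove Theorem \ref{main} (i) and (iii)}

We first reduce weak convergence to countably many scalar limits. Fix $b\in\X$,
and write the solution with drift $b_n$ as $X=Y+\mathsf Z$. Since
$|Y_t-Y_s|\le\int_s^t\|b(u)\|_\infty du$, the laws of $(Y,\mathsf Z)$ are tight in
$\cC\times D$. Addition is continuous on this product, so the laws
$Q^{b_n,\mathsf Z}$ are tight. As $b_n\to b$ in $L^1_t\cC^0_x$, every limit point
comes from a pair $(X,\mathsf Z)$ that satisfies \eqref{sde}. If $\mathsf Z$ is a
L\'evy process, the independence of its future increments from the past of
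$(X,\mathsf Z)$ passes to the limit, so this is a weak solution in the usual
sense. The same bound on $Y$ gives tightness along any sequence of noises tending
to $0$ uniformly in probability, and then the limit points have continuous paths.

Choose a countable dense set of times that contains $0$ and $1$, and contains no
fixed jump time in $(0,1)$ of the noises considered. Let $\mathfrak F$ be the
family of test functionals with times in this set and with factors $f_i$ in a
countable, uniformly dense family. By tightness, it suffices to prove each
convergence in Theorem \ref{main} on every $F\in\mathfrak F$. For fixed $n$ and
$F$, the map $b\mapsto Q^{b_n,\mathsf Z}(F)$ is continuous on $\X$, by
Gr\"onwall's inequality. So the sets of drifts obtained below are Borel, and it
remains to show that they contain $b=b_0+G$ almost surely.

The fields $b_n$ are adapted, and
$|b_n-b|\le C2^{-n\beta}(1+[b_0(t)]_\beta)$. For each c\`adl\`ag path $e$,
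Proposition \ref{two} gives
\[
\E\big|Q^{b_{n+1},e}(F)-Q^{b_n,e}(F)\big|^2\le C_e2^{-n\beta\mu}.
\]
Hence $Q^{b_n,e}(F)$ converges almost surely. By Fubini's theorem, for almost
every $\omega$ it converges for almost every $e$ with respect to the law of
$\mathsf Z$. Integrating in $e$ and using bounded convergence, we obtain (i).

Now apply Proposition \ref{two} with $e=e^1=0$, $v^1=v^2=b_n$, and with $e^2$ an
arbitrary path. The constant does not depend on $e^2$. We integrate $e^2$ against
the law of $\mathsf Z$, use Jensen's inequality and let $n\to\infty$. Since
$|F|\le1$, this gives
\begin{equation}\label{rate}
\E\big|Q^{b,\mathsf Z}(F)-Q^b(F)\big|^2
\le C\,\E(1\wedge\|\mathsf Z\|_\infty)^\mu ,
\end{equation}
with $C$ independent of $\mathsf Z$. Summing over $\mathsf Z=\mathsf Z^k$ proves
(iii).

\subsection{To prove Theorem \ref{main} (ii)}

To pass from sequences to all $\kappa$ we use a deterministic estimate.

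\begin{lemma}\label{energy}
For every $b\in\X$, every $n$, all $\kappa,\kappa'>0$ and every test functional
$F$ with $l+1$ factors,
\[
\big|Q^{b_n,L^\kappa}(F)-Q^{b_n,L^{\kappa'}}(F)\big|
\le\frac{l\,|\kappa-\kappa'|}{2\sqrt{\kappa\kappa'}} .
\]
\end{lemma}

\begin{proof}
By symmetry, the generator $\cL$ is a nonpositive self-adjoint Fourier multiplier
on $L^2(\T^d)$. Let $P^\kappa_{s,t}$ be the transition operators of \eqref{sde}
with drift $b_n$ and noise $L^\kappa$. For smooth $f$ and $g$, the functions
$u(r)=P^\kappa_{r,t}f$ and $\rho(r)=(P^{\kappa'}_{s,r})^*g$ are smooth in space
and solve
\[
\partial_ru+b_n\cdot\nabla u+\kappa\cL u=0,\qquad
\partial_r\rho+b_n\cdot\nabla\rho=\kappa'\cL\rho .
\]
Since $\operatorname{div}b_n=0$, the transition operators are contractions of
$L^2$, and
\[
2\kappa\int_s^t\langle-\cL u,u\rangle\,dr\le\|f\|_2^2,\qquad
2\kappa'\int_s^t\langle-\cL\rho,\rho\rangle\,dr\le\|g\|_2^2 .
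\]
Moreover,
$\langle g,(P^{\kappa'}_{s,t}-P^\kappa_{s,t})f\rangle
=(\kappa'-\kappa)\int_s^t\langle\cL\rho,u\rangle\,dr$. By the Cauchy--Schwarz
inequality,
$\|P^{\kappa'}_{s,t}-P^\kappa_{s,t}\|_{L^2\to L^2}
\le|\kappa-\kappa'|/(2\sqrt{\kappa\kappa'})$. Finally,
\[
Q^{b_n,L^\kappa}(F)=\big\langle f_0,P^\kappa_{t_0,t_1}
\big(f_1\cdots P^\kappa_{t_{l-1},t_l}f_l\big)\big\rangle ,
\]
and we change the $l$ operators one at a time.
\end{proof}

By (i), almost surely $Q^{b_n,L^\kappa}(F)$ converges for all rational
$\kappa>0$ and all $F\in\mathfrak F$. By Lemma \ref{energy} it then converges for
every $\kappa>0$, and the limits satisfy the inequality of that lemma.

Separating the jumps larger than $1$ and using Doob's inequality, we have
$\mathbb P(\sup_{t\le\kappa}|L_t|>r)\le C\kappa r^{-2}$ for $r\le1$. With
$r=\kappa^{1/3}$ this gives
$\E(1\wedge\|L^\kappa\|_\infty)^\mu\le C\kappa^{\mu/3}$ for $\kappa\le1$. Let
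$\kappa_k=e^{-\sqrt k}$. Then $\sum_k\kappa_k^{\mu/3}<\infty$, so by \eqref{rate}
we have $Q^{b,L^{\kappa_k}}(F)\to Q^b(F)$ almost surely. Since
$\kappa_{k+1}/\kappa_k\to1$, Lemma \ref{energy} extends this convergence to the
whole family $\kappa\downarrow0$. This completes the proof of Theorem
\ref{main}.\qed

\section{Proof of Theorem \ref{random}}\label{sec4}

We add a second random field, in which one spatial scale is active at a time.
This design is taken from \cite{HR,CHR}. In our situation it has to work against
an arbitrary $b_0$ of larger amplitude. We therefore use Nash's method \cite{Na},
which is insensitive to incompressible drifts.

Choose $\gamma$ with $\beta<\gamma<\min\{1/2,\beta/(1-\beta)\}$, so that
\eqref{gamma} holds, and put
\[
\vartheta=\frac{1-2\gamma}4,\qquad r_n=2^{-(1-\vartheta/(4d))^{-n}},\qquad
K_n=\lceil r_n^{-1-\vartheta}\rceil,\qquad a_n=K_n^{-\gamma},\qquad
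\tau_n=\frac{2^{-n}}{K_n}.
\]
Note that $r_{n-1}^{-d}=r_n^{-d+\vartheta/4}$. For $n\ge1$, divide
$[2^{-n},2^{-n+1}]$ into $K_n$ \emph{blocks} of length $\tau_n$. On a block
$[t,t+\tau_n]$ set
\[
G_n(s,x)=a_n\,\sigma(Kx)\,\tilde N\big((s-t)/\tau_n\big),
\]
where $K$ is uniform on $\{K_n+1,\dots,2K_n\}$ and $\tilde N$ is a copy of $N$.
All these variables, for all blocks, are independent of each other and of $G$.
Put $G_n=0$ at other times. As $\tilde N$ vanishes at $0$ and $1$, we have
$\|G_n\|_\X\le Ca_n\tau_n^{-\beta}=C2^{n\beta}K_n^{\beta-\gamma}$, which is
summable. So $G+\sum_nG_n$ has a compactly supported law in $\X$.

Fix $b_0\in\X$, and let
\[
b=b_0+G+\sum_{n\ge1}G_n,\qquad
v^i=\varrho_{2^{-i}}*b_0+G+\sum_{n\le i}G_n .
\]
Conditionally on $(G_n)_n$, Section \ref{sec3} applies with $b_0+\sum_nG_n$ in
place of $b_0$. Thus $Q^b$ exists almost surely, and by Proposition \ref{two},
\begin{equation}\label{conv}
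Q^{v^i,0}\to Q^b\quad\text{in probability as }i\to\infty .
\end{equation}

In the next two lemmas we fix $i$ and the realization of $G$, and we follow two
particles in the field $v^i$. The field $v=\varrho_{2^{-i}}*b_0+G$ satisfies
$\|v\|_{\infty,\beta}\le M_0$, with $M_0$ independent of $i$ and $G$. Constants
may depend on $M_0$, and we take $n_0\le n\le i$ with $n_0=n_0(M_0)$ large. Put
\[
s_n=c_2a_n\tau_n,\qquad
\mathcal H_n=\{(x,y)\in\T^{2d}:|x-y|_\T\le\sqrt d/K_n\},
\]
where $c_2>0$ is a small constant.

\begin{lemma}\label{block}
Let $\Psi:\T^{2d}\to\T^{2d}$ be the random flow of the pair across one block of
$G_n$. For a bounded function $u$ on $\T^{2d}$ put $u^+=\E[u\circ\Psi^{-1}]$.
Then, for all $h\in\R^{2d}$ with $|h|\le s_n$,
\[
\int_{\T^{2d}\setminus\mathcal H_n}|u^+(z+h)-u^+(z)|^2\,dz
\le C\big(\|u\|_2^2-\|u^+\|_2^2\big).
\]
\end{lemma}

\begin{proof}
Let $z=(x,y)\notin\mathcal H_n$. Some coordinate $\zeta$ of $x-y$ is at distance
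at least $1/K_n$ from $\mathbb Z$. Summing a geometric series gives
$\E\cos(2\pi K\zeta)\le1/2$, and hence
$\mathbb P(\cos(2\pi K\zeta)\le3/4)\ge1/7$. On this event
$|Kx-Ky|_\T\ge1/10$.

Fix such a $K$ and put $\epsilon=K\tau_n\le2^{1-n}$. Multiply the space variables
by $K$, reverse time, and rescale the block to $[0,1]$. The equation for
$\Psi^{-1}$ becomes an equation of the form \eqref{ode}, with $R=\mathrm{Id}$ and
\[
\|B\|_{\infty,0}\le C\epsilon,\qquad[B]_{\infty,\beta}\le C\epsilon K^{-\beta}.
\]
Its noise matrix consists of the columns of $-\epsilon a_n\Sigma_{1/20}$ other
than the auxiliary ones. We add the auxiliary columns. This does not affect the
solutions started at $Kz$ and $K(z+h)$: we have $K|h|\le C\epsilon$, and each
particle moves by at most $C\epsilon$, so for large $n$ both pairs stay at
distance more than $1/20$.

By Lemma \ref{ell} we can take $A=C_0\epsilon a_n$ and $\lambda=c$. Since
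$\gamma(1-\beta)<\beta$,
\[
A^{\beta-1}[B]_{\infty,\beta}\le C\epsilon^\beta K_n^{\gamma(1-\beta)-\beta}\le C .
\]
Thus $\Theta\le C$. By Lemma \ref{grad} (ii), the conditional laws of
$\Psi^{-1}(z)$ and $\Psi^{-1}(z+h)$ given $K$ are at total variation distance at
most $CK|h|/(\epsilon a_n)\le Cc_2\le1/2$. Averaging over $K$, we find that their
unconditional laws $\pi$ and $\pi'$ dominate a common measure of mass $1/14$. We
integrate the inequality
\[
|\pi(u)-\pi'(u)|^2\le2|u-\pi(u)|^2+2|u-\pi'(u)|^2
\]
against that measure, and obtain
\[
|u^+(z+h)-u^+(z)|^2\le28\big(\operatorname{Var}u(\Psi^{-1}(z))
+\operatorname{Var}u(\Psi^{-1}(z+h))\big).
\]
Since $\Psi$ preserves Lebesgue measure,
$\int\operatorname{Var}u(\Psi^{-1}(z))\,dz=\|u\|_2^2-\|u^+\|_2^2$. The lemma
follows.
\end{proof}

Call a function $u$ on $\T^{2d}$ \emph{$M$-admissible} if $0\le u\le M$ and
$\int u(x,y)\,dy\le1$ for all $x$. This implies $\|u\|_2^2\le M$. Admissibility
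is preserved when both particles are moved by one measure-preserving
diffeomorphism, and it is preserved by averaging.

\begin{lemma}\label{stage}
Let $u_0$ be $r_n^{-d}$-admissible, and put $u_{j+1}=u_j^+$ along the $K_n$
successive blocks of $G_n$. Then $u_{K_n}$ is the sum of an
$r_{n-1}^{-d}$-admissible function and a nonnegative function with integral at
most $Cr_n^{\vartheta/4}$.
\end{lemma}

\begin{proof}
Write $r=r_n$, $M=r^{-d}$ and $\rho=r^{1-\vartheta/2}$. The numbers $\|u_j\|_2^2$
decrease and are at most $M$. So for some $j$ we have
$\|u_{j-1}\|_2^2-\|u_j\|_2^2\le M/K_n$. Put $u=u_j$.

Let $h=(0,h')$ with $|h'|\le\rho$. The set of $z$ for which the segment $[z,z+h]$
meets $\mathcal H_n$ has measure at most $C\rho K_n^{1-d}$. For the other $z$ we
divide the segment into $\lceil\rho/s_n\rceil$ equal steps, and use the
Cauchy--Schwarz inequality and Lemma \ref{block}. This gives
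\[
\|u(\cdot+h)-u\|_2^2\le C\frac{\rho^2}{s_n^2}\,\frac M{K_n}+CM^2\rho K_n^{1-d}.
\]
The average of $u(\cdot+h)$ over $|h'|\le\rho$ is bounded by $C\rho^{-d}$ and has
integral at most $1$, by admissibility. Consequently,
\[
\|u_{K_n}\|_2^2\le\|u\|_2^2
\le CM\Big(\frac{\rho^2}{s_n^2K_n}+r^{-d}\rho K_n^{1-d}+r^d\rho^{-d}\Big).
\]
The three terms in the bracket satisfy
\[
\frac{\rho^2}{s_n^2K_n}\le C4^nr^{2-\vartheta-(1+\vartheta)(1+2\gamma)}
\le C4^nr^{\vartheta},\qquad
r^{-d}\rho K_n^{1-d}\le r^{(d-3/2)\vartheta},\qquad
r^d\rho^{-d}=r^{d\vartheta/2}.
\]
As $r_n$ decays doubly exponentially and $d\ge2$, we obtain
$\|u_{K_n}\|_2^2\le CMr^{\vartheta/2}$. Now truncate $u_{K_n}$ at the level
$M'=Mr^{\vartheta/4}=r_{n-1}^{-d}$. The part above this level has integral at
most $\|u_{K_n}\|_2^2/M'\le Cr^{\vartheta/4}$.
\end{proof}

We now finish the proof. Fix $t\in(0,1]$ and $k\ge n_0$ with $2^{-k}\le t$. For
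$n>k$, let $\phi_n\le r_n^{-d}$ be a continuous probability density on $\T^d$
supported in $\{|z|_\T\le Cr_n\}$. Let $\psi:\T^d\to[0,1]$ be continuous, with
$\psi(0)=1$ and support in $\{|z|_\T\le\eta\}$.

Start a pair with the density $\phi_n(x-y)$ in the field $v^i$, where $i\ge n$,
and condition on $G$. At time $2^{-n}$ its density is $r_n^{-d}$-admissible. The
blocks are independent, so we may apply Lemma \ref{stage} with the indices
$n,n-1,\dots,k+1$. It follows that the density at time $t$ is at most $r_k^{-d}$,
apart from a remainder of mass at most
$C\sum_{j>k}r_j^{\vartheta/4}\le Cr_k^{\vartheta/4}$. Hence
\[
\E\iint\phi_n(X_0-X_0')\,\psi(X_t-X'_t)\,Q^{v^i,0}(dX)\,Q^{v^i,0}(dX')
\le C\eta^dr_k^{-d}+Cr_k^{\vartheta/4}.
\]
By \eqref{conv}, the same bound holds for $Q^b$. Let $\pi_x$ be the law of $X_t$
under $Q^b_x$. As $n\to\infty$,
\[
\iint\phi_n(x-y)\Big(\iint\psi(z-z')\,\pi_x(dz)\pi_y(dz')\Big)dx\,dy
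\longrightarrow\int\Big(\iint\psi(z-z')\,\pi_x(dz)\pi_x(dz')\Big)dx .
\]
Indeed, if $\psi$ is a character of $\T^d$, this follows from the continuity of
translations in $L^2$, and the general case follows by uniform approximation.
Letting $\eta\to0$ and then $k\to\infty$, we conclude that
\[
\E\int_{\T^d}(\pi_x\otimes\pi_x)\{z=z'\}\,dx=0 .
\]
The integral inside the expectation is an iterated limit of continuous functions
of $Q^b$, so it is a Borel function of $b$. It vanishes almost surely for all
rational $t\in(0,1]$, whatever $b_0$ is. This proves Theorem \ref{random}.\qed

\section{Conclusions}

For almost every incompressible drift in $L^p_t\cC^\beta_x$ with $\beta p>1$, or
in $\cC^\beta_{t,x}$, equation \eqref{sde} has a canonical solution, whether or
not the noise is strong enough to give uniqueness. The zero-noise limit exists,
and it agrees with the limit of the mollified deterministic flows. For $p=\infty$
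and $\beta<1/2$ this limit is a random process on the integral curves of a fixed
deterministic field.

The results have the following limitations. The exceptional set of drifts is
allowed to depend on the noise and on the mollifier, although countably many of
each can be treated at once and, by Proposition \ref{two}, give the same $Q^b$.
Convergence is proved for absolutely continuous initial laws, not for individual
starting points. We do not know whether selection is prevalent among autonomous
drifts, among compressible drifts, or when $\beta p\le1$.

\end{document}
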